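\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\X}{\mathsf X}
\newcommand{\G}{\mathrm G}
\newcommand{\K}{\mathrm K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\wrho}{\widetilde\rho}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\theenumi}{\alph{enumi}}

\newtheorem{thm}{\textsf{Theorem}}
\newtheorem{pro}[thm]{\textsf{Proposition}}
\newtheorem{cor}[thm]{\textsf{Corollary}}
\newtheorem{lem}[thm]{\textsf{Lemma}}
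\theoremstyle{definition}
\newtheorem{rem}{\textsf{Remark}}

\begin{document}

\title[Resonances for the Laplacian in arbitrary rank]
{Resonances for the Laplacian\\ on Riemannian symmetric spaces:\\ the case of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 43A85; secondary: 58J50, 22E30}

\begin{abstract}
Let $\X=\G/\K$ be any Riemannian symmetric space of the noncompact type. We continue the resolvent of its Laplacian along every path which avoids an explicit discrete set, and we prove that each nonzero point of this set is singular on some branch. The singularities are sums of simple poles, square roots and logarithms. Resonances exist if and only if every simple factor of $\g$ has a compact Cartan subalgebra, with the possible exception of one factor $\mathfrak{sl}(3,\R)$ or $\mathfrak{so}(q,q)$, $q\geq 3$ odd. We find all the resonances and all the representations of $\G$ which occur in the residue operators. We also decide which singularities are met on the first branch beyond the continuous spectrum.
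\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The Laplacian of a noncompact manifold may have no eigenvalues. One then looks for discrete spectral data among the poles of the continuation of its resolvent through the continuous spectrum. These poles are the resonances. One wants to know how far the resolvent can be continued, whether resonances exist, where they are, and what their residues mean.

Let $\X=\G/\K$ be a Riemannian symmetric space of the noncompact type, and let $\Delta$ be its positive Laplacian, with spectrum $[\rho_\X^2,+\infty)$. We consider $R(z)=(\Delta-\rho_\X^2-z^2)^{-1}$, $\Im z>0$, as an operator from $C_c^\infty(\X)$ to $C^\infty(\X)$. In rank one the above questions were answered by Guillop\'e and Zworski \cite{GZ}, Miatello and Will \cite{MW}, and Hilgert and Pasquale \cite{HP}. Except on the odd dimensional real hyperbolic spaces, resonances exist, and their residues give the finite dimensional spherical representations of $\G$. In arbitrary rank, Mazzeo and Vasy \cite{MV} and Strohmaier \cite{St} continued $R(z)$ across the real axis. Unless all root multiplicities are even, their domain omits a half-line of the imaginary axis, and it is there that the resonances have to be sought.

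Hilgert, Pasquale and Przebinda crossed this half-line for $\SL(3,\R)/\SO(3)$ in \cite{HPP1}. They lifted the resolvent to a meromorphic function on a branched cover and computed its poles and residues. They went on to treat products of two rank one spaces \cite{HPP2}, and the root systems $BC_2$ and $C_2$ except for $\SO_0(p,2)$ with $p$ odd \cite{HPP3}. To our knowledge, this family, the split group $G_2$, and all spaces of rank at least three with an odd multiplicity have remained open. The general question is Problem 6.1 in \cite{Hi}.

In this paper we treat every $\X$. The singularities of the resolvent are indexed by certain affine subspaces $L\subseteq\mathfrak a^*$, called residual, which are cut out by orthogonal roots of odd multiplicity (Proposition \ref{pro:residual}). Let $c_L$ be the point of $L$ nearest to the origin. Our main result, Theorem \ref{thm:main}, says that $R(z)$ continues along all paths avoiding the points $\pm i|c_L|$, gives the singular part of every branch, and shows that every proper residual subspace contributes on some branch. The contribution of $L$ is a simple pole if $\dim L=0$, a square root singularity if $\dim L$ is odd, and a logarithmic singularity otherwise. Thus the meromorphic lift of \cite{HPP1} exists in all of rank two, but already for $\SL(4,\R)/\SO(4)$ there are branch points of infinite order (Corollary \ref{cor:log}).

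We call resonance a point $z_0\neq0$ at which some branch has a term $(z-z_0)^{-1}$ or $(z-z_0)^{-1/2}$. In the absence of logarithms this means a pole on the branched cover, as in \cite{HPP1}. Theorem \ref{thm:residues} lists the resonances and the representations in the ranges of the residue operators. Theorem \ref{thm:existence} classifies the spaces which have resonances. A necessary condition is $\rank\g-\rank\mathfrak k\leq1$. For instance, $\SL(N,\R)/\SO(N)$ has resonances only for $N\leq 4$, although its resolvent has infinitely many singular points for every $N\geq2$.

Finally, Theorem \ref{thm:principal} determines which $L$ contribute on the principal branch, the one reached directly through the spectrum. If $\g$ is simple and has a compact Cartan subalgebra, the terms $(z-z_0)^{-1}$ on this branch usually give exactly the finite dimensional spherical representations, as in rank one. The exceptions are $\mathfrak{so}(p,q)$ with $p>q\geq2$ and $p-q$ odd, where infinite dimensional representations occur as well, and $\mathfrak{sp}(n,\R)$, $n\geq3$, and $\mathfrak f_{4(4)}$, where all these terms lie on other branches (Corollary \ref{cor:finite}). We do not study the unitarizability of the representations.

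As in \cite{St} and \cite{HPP1}, we start from the means of the Plancherel density over spheres. Instead of deforming the sphere, we regard the two boundary values of these means as direct images of two distributions on $\mathfrak a^*$, and compare the distributions by a Plemelj formula in several variables. The notions of residual subspace and center, and the idea of moving base points to the centers, come from the residue calculus of Langlands \cite{La} and of Heckman and Opdam \cite{HO}. Related decompositions and wall-crossing formulas are due to Paradan, see \cite{Pa} and \cite{BV}. The local types of the singularities are those which the theory of pinched integrals \cite{Ph} leads one to expect. No results of these five works are needed in the proofs.

\subsection*{Notation}
We write $\N=\{0,1,2,\dots\}$ and $\C^\pm=\{s\in\C;\ \pm\Im s>0\}$. The unit sphere of a Euclidean space $U$ is $\mathrm S(U)$. Its surface measure is $d\theta$, which is the counting measure if $\dim U=1$. The direction of an affine subspace $L$ is $\vec L$. All hyperplanes are real, and we do not distinguish them in the notation from their complexifications.

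\section{Preliminaries}

\subsection{Structure of $\X$}\label{sub:structure}
Let $\G$ be a connected semisimple Lie group with finite center and no compact factors, $\K$ a maximal compact subgroup, and $\g=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition. Let $\mathfrak a\subseteq\mathfrak p$ be maximal abelian. The Killing form makes $V=\mathfrak a^*$ a Euclidean space. Set
\[
n=\dim V,\qquad \delta=\rank\g_\C-\rank\mathfrak k_\C .
\]
Let $\Sigma$ be the restricted root system, with multiplicities $m_\beta$ (zero if $\beta\notin\Sigma$) and Weyl group $W$. Fix positive roots and let $\rho=\frac12\sum_{\beta>0}m_\beta\beta$, so that $\rho_\X=|\rho|$. For $\beta$ in $\Sigma_*=\{\beta\in\Sigma;\ 2\beta\notin\Sigma\}$ and $\nu\in V_\C$ put
\[
\beta^\vee=\frac{2\beta}{\inner\beta\beta},\qquad \nu_\beta=\tfrac12\inner{\nu}{\beta^\vee},\qquad \wrho_\beta=\tfrac12m_\beta+\tfrac14m_{\beta/2}.
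\]
Then $\rho_\beta\geq\wrho_\beta$ for $\beta\in\Sigma_*^+$, with equality for the simple roots of $\Sigma_*$.

The roots of odd multiplicity form a root system $\Phi\subseteq\Sigma_*$. We use two facts from the tables in \cite[Ch.~X]{He1}. If $\g$ is simple, then $\Phi$ is empty, or equal to $\Sigma_*$, or the set of long roots of $\Sigma_*$. If $\beta,\beta/2\in\Sigma$, then $m_{\beta/2}$ is even and $\{\pm\beta\}$ is an irreducible component of $\Phi$. In particular, $2\wrho_\beta$ is an integer, which is odd on the components of $\Phi$ of rank at least two.

A \emph{frame} is a subset $\{\beta_1,\dots,\beta_k\}$ of $\Phi$, possibly empty, whose coroots are strongly orthogonal in $\Phi^\vee$. This means that $\beta_i\perp\beta_j$ and $\beta_i^\vee\pm\beta_j^\vee\notin\Phi^\vee$ for $i\neq j$. We have
\begin{equation}\label{eq:delta}
\max\{k;\ \text{there is a frame with $k$ elements}\}=n-\delta .
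\end{equation}
Indeed, take a Cartan subalgebra containing $\mathfrak a$. Complex conjugation permutes its roots with a given restriction $\beta$ and fixes at most one of them. So $\Phi$ is its system of real roots. By the classification of Cartan subalgebras \cite{Su}, the largest strongly orthogonal sets of real roots have $n-\delta$ elements. In any reduced root system, an orthogonal set can be made strongly orthogonal by repeatedly replacing two of its roots by their sum and difference. Applying this to $\Phi$ and to $\Phi^\vee$ gives \eqref{eq:delta}.

\subsection{The Plancherel density}
Let $c_{\mathrm{HC}}$ be Harish-Chandra's $c$-function. By the Gindikin--Karpelevich formula, see \cite[Lemma 1]{HPP3}, the function $[c_{\mathrm{HC}}(\nu)c_{\mathrm{HC}}(-\nu)]^{-1}$ is a nonzero constant multiple of
\begin{equation}\label{eq:mu}
\mu=PQ,\qquad P(\nu)=\prod_{\beta\in\Sigma_*^+}P_\beta(\nu_\beta),\qquad Q(\nu)=\prod_{\beta\in\Phi^+}\cot\pi(\nu_\beta-\wrho_\beta),
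\end{equation}
where
\[
P_\beta(x)=x\prod_{j=0}^{m_{\beta/2}/2-1}\Big(x-\frac{m_{\beta/2}}4+\frac12+j\Big)\prod_{j=0}^{2\wrho_\beta-2}(x-\wrho_\beta+1+j).
\]
The zeros of $P_\beta$ lie in $(-\wrho_\beta,\wrho_\beta)$. They include $0$ and all points of $\wrho_\beta+\Z$ in this interval. Collecting the factors which belong to one root, we write $\mu(\nu)=\prod_{\beta\in\Sigma_*^+}\vartheta_\beta(\nu_\beta)$. Each $\vartheta_\beta$ is even, has a double zero at $0$, and depends only on the $W$-orbit of $\beta$.

\subsection{Eigenspace representations}\label{sub:reps}
Let $\varphi_\nu$, $\nu\in V_\C$, be the spherical functions, parameterized so that $\varphi_\rho=1$, and let $\times$ be the convolution on $\X$. The closure in $C^\infty(\X)$ of $C_c^\infty(\X)\times\varphi_\nu$ is the irreducible spherical representation $\mathcal E_{(\nu)}(\X)$ generated by $\varphi_\nu$. For dominant $\nu\in V$, it is finite dimensional if and only if
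\begin{equation}\label{eq:CH}
\nu_\beta\in\wrho_\beta+\N\quad\text{for every simple root $\beta$ of $\Sigma_*$}.
\end{equation}
See \cite[Propositions 1 and 21]{HPP1}, which are stated for arbitrary $\X$.

\subsection{The resolvent of the Laplacian}\label{sub:resolvent}
For $f\in C_c^\infty(\X)$ and $y\in\X$ set
\[
h(\nu)=(f\times\varphi_\nu)(y).
\]
This function is entire, $W$-invariant and rapidly decreasing on $iV$. Given $\nu$, one can choose $f$ and $y$ with $h(\nu)\neq0$. By applying an invariant differential operator to $f$, one can multiply $h$ by any $W$-invariant polynomial, see \cite[Ch.~II, \S5]{He2}.

We use the variable $s=-z^2$. Up to a nonzero constant, which we omit, $[R(z)f](y)$ equals
\begin{equation}\label{eq:R}
\cR(s)=\int_V\frac{h(i\lambda)\mu(i\lambda)}{s+|\lambda|^2}\,d\lambda\qquad(s\in\C\setminus(-\infty,0]),
\end{equation}
see \cite[Section 1.4]{HP}. The dependence on $f$ and $y$ is suppressed. All coefficients called constants below are independent of $f$ and $y$.

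\section{An initial holomorphic extension of the resolvent}

This section restates the extension of \cite{St} and \cite{MV} in the form that we need.

\begin{lem}\label{lem:mean}
Let $U\neq0$ be a Euclidean space. Let $g$ be meromorphic on $U_\C$, with poles on a locally finite family of affine hyperplanes not containing $0$. Then $u\mapsto\int_{\mathrm S(U)}g(\sqrt u\,\theta)\,d\theta$ is holomorphic on $\C\setminus[u_0,+\infty)$ for some $u_0>0$. Near each point of the cut it is $O(|\Im u|^{-N})$ for some $N$.
\end{lem}
\begin{proof}
On a bounded set, $g$ is a holomorphic function divided by finitely many factors $1-\ell$, with $\ell$ a real linear form. We have $|1-\zeta\ell(\theta)|\geq|\Im\zeta|/|\zeta|$. Moreover, the integral is an even function of $\zeta=\sqrt u$, holomorphic near $0$.
\end{proof}

With the principal value of the power, define
\[
F_V(u)=\int_{\mathrm S(V)}(h\mu)(\sqrt u\,\theta)\,d\theta,\qquad E_V^\pm(s)=\tfrac12s^{n/2-1}F_V(s)\quad(s\in\C^\pm).
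\]

\begin{pro}\label{pro:initial}
There are nonzero constants $C_\pm$ such that $\cR$ continues from $\C^\mp$ across $(-\infty,0)$ to the function $\cR+C_\pm E_V^\pm$ on $\C^\pm$.
\end{pro}
\begin{proof}
In polar coordinates, $\cR(s)=\frac12\int_0^\infty u^{n/2-1}F_V(-u)(s+u)^{-1}du$. Hence
\[
\cR(s+i0)-\cR(s-i0)=-\pi i(-s)^{n/2-1}F_V(s)\qquad(s<0).\qedhere
\]
\end{proof}

We call $\cR+C_+E_V^+$ the \emph{principal branch}. It is the continuation of $R(z)$ through the positive real axis to the fourth quadrant. The negative imaginary $z$-axis corresponds to $s>0$.

\section{Analytic extension}

\subsection{Residual subspaces}
Let $U$ be a Euclidean space. Let $g\not\equiv0$ be meromorphic on $U_\C$ and real on $U$, and suppose that its zeros and poles form a locally finite family of affine hyperplanes $H$. Fix a real affine equation $\ell_H=0$ for each of them. For an affine subspace $L\subseteq U$ set
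\[
o(L)=\sum_{H\supseteq L}\ord_Hg,\qquad \omega_L=\prod_{H\supseteq L}\ell_H^{\,\ord_Hg},\qquad g_L=(g/\omega_L)\big|_{L_\C}.
\]
We say that $g$ is \emph{admissible} if $o(L)\geq-\codim L$ for all $L$. The subspaces for which equality holds are then called \emph{residual}. They include $U$. A residual subspace is the intersection of the $H$ containing it, so only finitely many of them meet a bounded set.

The order of $g_L$ along a hyperplane $L'$ of $L$ is $o(L')-o(L)$. So, if $L$ is residual, the poles of $g_L$ are simple and lie exactly on the residual hyperplanes $L'$ of $L$. Let $t$ be a signed distance to such an $L'$ in $L$. Then
\begin{equation}\label{eq:r}
(t\,g_L)\big|_{L'}=r\,g_{L'},\qquad\text{where } r=(t\,\omega_{L'}/\omega_L)\big|_L\ \text{ is a nonzero real constant.}
\end{equation}
We call $a\in U$ a \emph{base point} if, for every residual $L$, the orthogonal projection $a_L$ of $a$ to $L$ lies on no residual hyperplane of $L$. Given a base point, we write $r(L,L')$ for the constant \eqref{eq:r} with the sign of $t$ fixed by $t(a_L)<0$.

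A \emph{graded root system} is a reduced root system $\Psi$ with a homomorphism from its root lattice to $\Z/2\Z$. Its roots are thus even or odd. We say that $\Psi$ is \emph{split} if it contains $\rank\Psi$ strongly orthogonal odd roots. In this case the product $w_\Psi$ of their reflections is $-1$ on the span of $\Psi$ and $+1$ on its orthogonal complement.

\begin{lem}\label{lem:graded}
Let $\Psi$ be a graded root system with $N_0$ even and $N_1$ odd positive roots.
\begin{enumerate}
\item We have $N_1-N_0\leq\rank\Psi$, with equality if and only if $\Psi$ is split.
\item If $\Psi$ is split and $\Psi'$ is a split subsystem of rank one less, then some root of $\Psi$ is orthogonal to $\Psi'$.
\end{enumerate}
\end{lem}
\begin{proof}
There is a real semisimple Lie algebra $\g_\Psi=\mathfrak k'\oplus\mathfrak p'$ with a compact Cartan subalgebra whose root system is $\Psi$ and whose noncompact roots are the odd ones. Let $\mathfrak a'\subseteq\mathfrak p'$ be maximal abelian, with centralizer $\mathfrak m'$ in $\mathfrak k'$. The restricted root decomposition gives
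\[
2N_1-2N_0-\rank\Psi=\dim\mathfrak p'-\dim\mathfrak k'=\dim\mathfrak a'-\dim\mathfrak m'\leq\rank\Psi .
\]
Equality holds if and only if $\dim\mathfrak a'=\rank\Psi$, that is, $\g_\Psi$ is a split Lie algebra. Since $\dim\mathfrak a'$ is the largest number of strongly orthogonal noncompact roots \cite[\S4]{KW}, this proves (a). In (b), the element $w_\Psi w_{\Psi'}$ of the Weyl group of $\Psi$ is a reflection which fixes $\Psi'$. Every reflection in a Weyl group is the reflection in a root.
\end{proof}

We now take $g=\mu$. For an affine subspace $L\subseteq V$, let $\Psi_L$ be the set of $\beta^\vee\in\Phi^\vee$ such that $2\nu_\beta$ is constant on $L$ with an integer value. Declare $\beta^\vee$ odd if $\nu_\beta\in\wrho_\beta+\Z$ on $L$, and even otherwise. By Section \ref{sub:structure}, this is a graded root system, and it is a closed subsystem of $\Phi^\vee$. The \emph{center} $c_L$ is the orthogonal projection of $0$ to $L$. We put $s_L=|c_L|^2$.

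\begin{pro}\label{pro:residual}
The functions $Q$ and $\mu$ are admissible.
\begin{enumerate}
\item The residual subspaces of $Q$ are the subspaces
\begin{equation}\label{eq:L}
L=\{\nu\in V;\ \nu_{\beta_j}=a_j,\ 1\leq j\leq k\},
\end{equation}
where $\{\beta_1,\dots,\beta_k\}$ is a frame and $a_j\in\wrho_{\beta_j}+\Z$. Those of $\mu$ are the subspaces \eqref{eq:L} on which $P\not\equiv0$. Their dimensions are exactly $\delta,\delta+1,\dots,n$, and
\[
c_L=\sum_ja_j\beta_j,\qquad s_L=\sum_ja_j^2|\beta_j|^2 .
\]
\item The origin is a base point for $\mu$.
\item Let $L$ be residual for $\mu$. Near $c_L$, the function $\mu_L$ is a nonvanishing holomorphic function times the square of a product of real linear forms in $\nu-c_L$. Their number is $j_L=\frac12(o(c_L)-o(L))$.
\end{enumerate}
\end{pro}
\begin{proof}
The factor of $Q$ attached to $\beta$ has a simple pole along $L$ if $\beta^\vee\in\Psi_L$ is odd, a simple zero if $\beta^\vee\in\Psi_L$ is even, and neither if $\beta^\vee\notin\Psi_L$. By Lemma \ref{lem:graded}, the order of $Q$ along $L$ is at least $-\rank\Psi_L\geq-\codim L$. It equals $-\codim L$ if and only if $\Psi_L$ is split of rank $\codim L$, which means \eqref{eq:L}. The statements on $\mu=PQ$ follow. For a fixed frame, the union of the subspaces \eqref{eq:L} is Zariski dense, so $P\not\equiv0$ on some of them. The list of dimensions is therefore given by \eqref{eq:delta}.

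Let $L'$ be a residual hyperplane of a residual subspace $L$ of $\mu$. By Lemma \ref{lem:graded}(b), some $\beta^\vee\in\Psi_{L'}$ is orthogonal to $\Psi_L$, hence to $c_L$. On $L'$ the function $\nu_\beta$ is constant, and it is nonzero because it divides $P$. So $c_L\notin L'$, which proves (b).

By (b), $\mu_L$ is holomorphic near $c_L$. Consider a hyperplane of $L$ through $c_L$, with normal $e\in\vec L$. The order of $\mu_L$ along it is the sum of the orders of $\vartheta_\beta$ at $(c_L)_\beta$, over the $\beta\in\Sigma_*$ whose projection to $\vec L$ is a positive multiple of $e$. The involution $w_{\Psi_L}\in W$ permutes these roots and changes the sign of $(c_L)_\beta$. Two exchanged roots contribute equally. A fixed root has $(c_L)_\beta=0$ and contributes $2$. So the order is even, which proves (c).
\end{proof}

From now on, residual subspaces of $V$ are those of $\mu$, and the base point is $0$. The set
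\[
\cS=\{s_L;\ L\text{ residual}\}\subset[0,+\infty)
\]
is closed and discrete. By (b), $s_{L'}>s_L$ if $L'$ is a residual hyperplane of $L$. Since $\mu$ is holomorphic at $0$, we have $s_L=0$ only for $L=V$.

\subsection{Boundary values and residues}\label{sub:Plemelj}
We recall some properties of boundary values, see \cite[Theorem 3.1.15]{Ho}. Near a real point $x_0$, let $g$ be a holomorphic function divided by a product of real affine functions vanishing at $x_0$. Let $\xi$ be a real vector transversal to their zero sets. Then $g(x+i\eps\xi)$ has a distributional limit near $x_0$ as $\eps\downarrow0$. It depends only on the connected component of $\xi$ in the set of transversal vectors. On a small wedge around the direction $i\xi$, repeated integration gives $g=\partial_\xi^N\widetilde g$ with $\widetilde g$ holomorphic and continuous up to the edge. It follows that, if $\xi=\pm(x_0-b)$, then $g(x\pm i\eps(x-b))$ has the same limit near $x_0$.

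Let $g$ be admissible on $U$ and let $L$ be residual, with Euclidean measure $dx_L$. For $b\in L$ outside the poles of $g_L$ we may therefore define a distribution on $U$ by
\[
T^\pm_{L,b}=\lim_{\eps\downarrow0}g_L\big(x\pm i\eps(x-b)\big)\,dx_L .
\]
If $L$ is a point, this is $g_L$ times the Dirac measure. Given a base point $a$, we put $T_L^\pm=T^\pm_{L,a_L}$.

Fix an open ball $B\subset U$. By a \emph{wall} of $L$ we mean one of the finitely many polar hyperplanes of $g_L$ which meet $B$. On $B$, the distribution $T^\pm_{L,b}$ is defined as soon as $b$ lies on no wall, and it does not change as long as $b$ crosses no wall.

\begin{lem}\label{lem:cross}
Suppose that the segment $[b,b']\subset L$ meets exactly one wall $L'=\{t=0\}$, at $b''$, and that $t(b)<0<t(b')$. Then, with $r$ as in \eqref{eq:r},
\begin{equation}\label{eq:cross}
T^\pm_{L,b}-T^\pm_{L,b'}=\mp2\pi i\,r\,T^\pm_{L',b''}\qquad\text{on }B.
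\end{equation}
\end{lem}
\begin{proof}
Every wall of $L'$ lies in another wall of $L$, so the right-hand side is defined. We may move $b$ and $b'$ close to $b''$. Near a point outside $L'$ both sides vanish. Near $x_0\in L'\cap B$ write
\[
g_L=r\,t^{-1}(g_{L'}\circ\mathrm{pr})+g_1,
\]
where $\mathrm{pr}$ is the orthogonal projection to $L'$. The function $g_1$ has no pole along $L'$, and its polar hyperplanes through $x_0$ do not contain $b''$. So it has the same boundary value in the directions $\pm(x_0-b)$ and $\pm(x_0-b')$. The corresponding boundary values of the first term are $r(t\pm i0)^{-1}\otimes T^\pm_{L',b''}$ and $r(t\mp i0)^{-1}\otimes T^\pm_{L',b''}$. The one-variable Plemelj formula gives \eqref{eq:cross}.
\end{proof}

\begin{pro}\label{pro:Plemelj}
Let $g$ be admissible, with base point $a$. There are unique real numbers $\kappa(L,L')$, indexed by the pairs $L'\subseteq L$ of residual subspaces, such that
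\begin{equation}\label{eq:Plemelj}
T_L^\pm=\sum_{L'\subseteq L}(\mp2\pi i)^{\dim L-\dim L'}\kappa(L,L')\,T_{L'}^\mp .
\end{equation}
We have $\kappa(L,L)=1$, and $\kappa(L,L')=r(L,L')$ if $L'$ is a hyperplane of $L$. The number $\kappa(U,L)$ does not change if $g$ is replaced by the restriction of $\omega_L$ to $a+\vec L^\perp$, and $L$ by the point $a_L$.
\end{pro}
\begin{proof}
The $T^-_{L'}$ with $L'$ meeting a given open set are linearly independent on that set: in a relation, look at a generic point of an $L'$ of maximal dimension. This gives uniqueness, and it suffices to prove existence on each ball $B$. The two formulas \eqref{eq:Plemelj} are complex conjugate, so we consider the upper sign.

We show by induction on $\dim L$ that, on $B$, every $T^\pm_{L,b}-T_L^-$ is a real linear combination of the $(2\pi i)^{\dim L-\dim L'}T^-_{L'}$ with $L'\subsetneq L$. This is clear for points. Otherwise choose $v\in\vec L$ transversal to all walls. For large $\tau$ and all $x_0\in L\cap B$, the vectors $x_0-(b-\tau v)$ and $-(x_0-(b+\tau v))$ both have direction close to $v$. Hence
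\[
T^+_{L,b-\tau v}=T^-_{L,b+\tau v}\qquad\text{on }B.
\]
Any two points outside the walls can be joined by a polygonal path which crosses one wall at a time. Thus we can pass from $T^\pm_{L,b}$ to $T_L^-$ by this identity and finitely many applications of Lemma \ref{lem:cross}. The induction hypothesis applies to the terms picked up on the way.

The coefficient of a hyperplane $L'$ of $L$ is read off from the one-variable formula at a generic point of $L'$. Finally, $\omega_L$ is admissible, and its residual subspaces are those of $g$ which contain $L$. Near a generic point of $L$, the function $g/\omega_L$ is holomorphic and nonzero. Dividing \eqref{eq:Plemelj} for $T_U^+$ by it gives the same formula for $\omega_L$, and $\omega_L$ is invariant under translations by $\vec L$. The last statement follows by uniqueness.
\end{proof}

\subsection{Extension of the functions $E_L$}
We return to $\mu$. For a residual subspace $L$ of dimension $d\geq1$ set
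\begin{equation}\label{eq:FL}
F_L(u)=\int_{\mathrm S(\vec L)}(h\mu_L)(c_L+\sqrt u\,\theta)\,d\theta,\qquad
E_L^\pm(s)=\tfrac12(s-s_L)^{d/2-1}F_L(s-s_L),
\end{equation}
where $s\in\C^\pm$ and the power has its principal value. Lemma \ref{lem:mean} applies to $F_L$ by Proposition \ref{pro:residual}(b). For $d=0$ let $F_L$ be the constant function $h(c_L)\mu_L$, and put $E_L^\pm=0$. In all cases define, for $s$ near $s_L$,
\begin{equation}\label{eq:ZL}
Z_L(s)=\sigma_d(s-s_L)F_L(s-s_L),\qquad
\sigma_d(u)=\begin{cases}
-\frac1{2\pi i}\,u^{-1}&\text{if }d=0,\\[2pt]
\frac14\,u^{d/2-1}&\text{if $d$ is odd},\\[2pt]
-\frac1{4\pi i}\,u^{d/2-1}\log u&\text{if $d\geq2$ is even},
\end{cases}
\end{equation}
where $0<\arg u<2\pi$. For $w\in W$, the function $Z_{wL}$ is a nonzero constant multiple of $Z_L$. By Proposition \ref{pro:residual}(c), there is a constant $C_L\neq0$ with
\begin{equation}\label{eq:leading}
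F_L(u)=C_L\,(f\times\varphi_{c_L})(y)\,u^{j_L}+O(u^{j_L+1}).
\end{equation}
We abbreviate $\kappa^\pm(L,L')=(\mp2\pi i)^{\dim L-\dim L'}\kappa(L,L')$.

\begin{pro}\label{pro:E}
Let $L$ be residual of dimension $d\geq1$, and let $I$ be a component of $\R\setminus\cS$.
\begin{enumerate}
\item The function $E_L^\pm$ continues across $I$ to $\C^\mp$. If $I$ lies to the left of $s_L$, the continuation is $(-1)^dE_L^\mp$. Otherwise it is
\[
\sum_{L'\subseteq L,\ s_{L'}\leq\inf I}\kappa^\pm(L,L')E_{L'}^\mp .
\]
\item If $s_0\in\cS$ and $s_0>s_L$, then
\[
E_L^+-\sum_{L'\subsetneq L,\ s_{L'}=s_0}\kappa^+(L,L')Z_{L'}
\]
extends holomorphically to a neighborhood of $s_0$. At a point $s_0<s_L$, the function $E_L^+$ itself extends holomorphically. At $s_L$, it does so if $d$ is even, and it equals $2Z_L$ if $d$ is odd.
\end{enumerate}
\end{pro}
\begin{proof}
The statements which concern points $s\leq s_L$ follow from \eqref{eq:FL}. Let $\tau_L^\pm$ be the direct image of $hT_L^\pm$ under the proper map $V\ni\nu\mapsto|\nu|^2\in\R$. For $\chi\in C_c^\infty(\R)$, polar coordinates in $L$ around $c_L$ give
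\[
\tau_L^\pm(\chi)=\lim_{\eps\downarrow0}\frac12\int_0^\infty F_L\big((1\pm i\eps)^2u\big)\,u^{d/2-1}\chi(s_L+u)\,du .
\]
Here we used that $h(x\pm i\eps(x-c_L))$ tends to $h(x)$ in $C^\infty$. Hence $\tau_L^\pm$ vanishes for $s<s_L$ and equals $E_L^\pm(s\pm i0)$ for $s>s_L$. Near $s_L$, the choice of $\sigma_d$ gives
\[
\tau_L^\pm=Z_L(s+i0)-Z_L(s-i0).
\]
These three statements also hold for $d=0$. By \eqref{eq:Plemelj},
\begin{equation}\label{eq:tau}
\tau_L^\pm=\sum_{L'\subseteq L}\kappa^\pm(L,L')\,\tau_{L'}^\mp .
\end{equation}
Two holomorphic functions of polynomial growth on the two sides of an interval continue each other if they have the same distributional boundary value on it \cite[Theorems 3.1.11 and 3.1.12]{Ho}. Restricting \eqref{eq:tau} to $I$ thus proves (a). Near $s_0>s_L$, formula \eqref{eq:tau} says that the function in (b) has the same boundary value as the function
\[
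\sum_{L'\subseteq L,\ s_{L'}<s_0}\kappa^+(L,L')E_{L'}^--\sum_{L'\subsetneq L,\ s_{L'}=s_0}\kappa^+(L,L')Z_{L'}
\]
has from below. This proves (b).
\end{proof}

\subsection{Absence of cancellations}
Many residual subspaces can have the same value $s_L$, and some of the numbers $\kappa(V,L)$ vanish. The next two lemmas will show that nevertheless no subspace is lost.

\begin{lem}\label{lem:independent}
Let $L_1,\dots,L_m$ be residual subspaces in distinct $W$-orbits, with $s_{L_j}=s_0$. If the $A_j$ are constants such that $\sum_jA_jZ_{L_j}$ extends holomorphically to $s_0$ for all $f$ and $y$, then all $A_j$ are zero.
\end{lem}
\begin{proof}
Otherwise, we may assume that all $A_j\neq0$ and that $L=L_1$ has maximal dimension. The polynomial
\[
\Pi(\nu)=\prod_{j\geq2}\prod_{w\in W}\operatorname{dist}(\nu,wL_j)^2
\]
is $W$-invariant, nonnegative on $V$, and not identically zero on $L$. By Section \ref{sub:resolvent} we can arrange that $h=\Pi h_0$ with $h_0(c_L)\neq0$. Then $F_{L_j}=0$ for $j\geq2$. By Proposition \ref{pro:residual}(c), the lowest Taylor term of $h\mu_L$ at $c_L$ is a nonzero multiple of a nonzero nonnegative polynomial on $\vec L$. So $F_L\not\equiv0$, and $Z_L$ is not holomorphic at $s_0$.
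\end{proof}

Let $L$ be residual of codimension $k\geq1$. A \emph{flag} ending at $L$ is a chain of residual subspaces $V=L_0\supset L_1\supset\dots\supset L_k=L$ with $\codim L_j=j$. Its \emph{type} is the strictly increasing sequence $(s_{L_1},\dots,s_{L_k})$. For $\mathbf s=(s_1,\dots,s_k)$ set
\[
N(L,\mathbf s)=\sum\ \prod_{j=1}^kr(L_{j-1},L_j),
\]
where the sum is over the flags of type $\mathbf s$ ending at $L$. By \eqref{eq:r}, $N(L,\mathbf s)\mu_L$ is a sum of iterated residues of $\mu$, defined without reference to the equations $\ell_H$. Therefore
\begin{equation}\label{eq:NW}
N(wL,\mathbf s)Z_{wL}=N(L,\mathbf s)Z_L\qquad(w\in W).
\end{equation}

\begin{lem}\label{lem:flags}
With the convention $s_0=0$,
\[
\omega_L(0)=(-1)^k\sum_{\mathbf s}N(L,\mathbf s)\prod_{j=1}^k\frac{\sqrt{s_j-s_{j-1}}}{s_j}.
\]
In particular, $N(L,\mathbf s)\neq0$ for some $\mathbf s$.
\end{lem}
\begin{proof}
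No root hyperplane contains $L$, so $\omega_L(0)$ is finite and nonzero. The formula follows by induction on $k$ from the case $x=0$ of the identity
\begin{equation}\label{eq:flagstep}
\inner{x-c_L}{c_L}\,\omega_L(x)=\sum_Mr(M,L)\sqrt{s_L-s_M}\;\omega_M(x),
\end{equation}
where $M$ runs over the residual subspaces which contain $L$ as a hyperplane.

To prove \eqref{eq:flagstep}, define the order of a rational function along a subspace as the vanishing order of its numerator minus that of its denominator. We use the following fact. \emph{Let $\phi$ be a rational function, homogeneous of degree $-m<0$, whose denominator is a product of real linear forms. Suppose that its order along every real linear subspace $Y$ is at least $-\codim Y$, with strict inequality if $\codim Y=m$. Then $\phi=0$.} Indeed, if $m=1$ then $\phi$ has no poles. If $m>1$, its poles are simple, and its residue $(\ell\phi)|_{\ell=0}$ on each hyperplane satisfies the hypotheses with $m-1$. By induction $\phi$ again has no poles. As its degree is negative, it is zero.

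On $M$, the signed distance $t$ to $L$ satisfies $\inner{x-c_L}{c_L}=t\sqrt{s_L-s_M}$. So, by \eqref{eq:r},
\begin{equation}\label{eq:onM}
\inner{x-c_L}{c_L}\,\omega_L/\omega_M=r(M,L)\sqrt{s_L-s_M}\qquad\text{on }M.
\end{equation}
For $k=1$ this is \eqref{eq:flagstep}. Let $k\geq2$, and let $\phi$ be the difference of the two sides of \eqref{eq:flagstep}. View it as a function on $\vec L^\perp$ with origin $c_L$. It is homogeneous of degree $1-k$, and the $M$ become lines. The order of $\omega_M$ along $Y$ is that of $\omega_L$ along $Y+M$. Hence each term of $\phi$ has order at least $-\codim Y$ along $Y$. Along a line $Y$, this bound can be attained only if $Y$ is one of the $M$, and only by the left-hand side and the term of this $M$. By \eqref{eq:onM}, the difference of these two terms has larger order. So $\phi=0$.
\end{proof}

\subsection{Extension of the resolvent}
By a \emph{branch} we mean a function on $\C^+$ obtained from $\cR$ by analytic continuation along a path in $\C\setminus\cS$. The same path is used for all $f$ and $y$. For $s_0\in\cS$, let $\mathcal L(s_0)$ be a set of representatives of the $W$-orbits of residual subspaces with $s_L=s_0$.

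\begin{thm}\label{thm:main}
Let $\X$ be any Riemannian symmetric space of the noncompact type, and let $f\in C_c^\infty(\X)$ and $y\in\X$.
\begin{enumerate}
\item The resolvent $\cR(s)$ continues analytically along every path in $\C\setminus\cS$.
\item Let $\widetilde\cR$ be a branch and let $s_0\in\cS\setminus\{0\}$. There are unique constants $A_L$, depending only on the path, such that
\begin{equation}\label{eq:main}
\widetilde\cR(s)=H(s)+\sum_{L\in\mathcal L(s_0)}A_LZ_L(s)
\end{equation}
with $H$ holomorphic in a neighborhood of $s_0$. The functions $Z_L$ are given by \eqref{eq:ZL}, and their leading terms by \eqref{eq:leading}. On the principal branch,
\begin{equation}\label{eq:Aprincipal}
A_L=C_+(-2\pi i)^{\codim L}\,|W\cdot L|\;\kappa(V,L).
\end{equation}
\item For every residual $L\neq V$ there is a branch with $A_L\neq0$. It can be reached by a path along which $z$ crosses the real axis once and then tends to $-i|c_L|$ within the lower half-plane.
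\end{enumerate}
Thus the nonzero singular points of the continued resolvent are exactly the points of $\cS\setminus\{0\}$.
\end{thm}
\begin{proof}
Up to homotopy, a path crosses $\R$ finitely many times. The function \eqref{eq:R} is holomorphic across $(0,+\infty)$. By Propositions \ref{pro:initial} and \ref{pro:E}(a), the continuation after each crossing is $\cR$ plus a finite linear combination of the $E_L^\pm$, with constant coefficients. This proves (a). Formula \eqref{eq:main} then follows from Proposition \ref{pro:E}(b), and uniqueness from Lemma \ref{lem:independent}. Since $T_V^+$ is $W$-invariant, the uniqueness in Proposition \ref{pro:Plemelj} gives $\kappa(V,wL)Z_{wL}=\kappa(V,L)Z_L$. This yields \eqref{eq:Aprincipal}.

For (c), let $I_0$ be the component of $\R\setminus\cS$ with left endpoint $0$, and let $\sigma\in\cS\setminus\{0\}$. Continue a function from $\C^+$ to $\C^-$ through the component with left endpoint $\sigma$, and back to $\C^+$ through $I_0$. Do the same with the component with right endpoint $\sigma$. Let $\Var_\sigma$ denote the first result minus the second. This operation preserves the linear combinations of branches. We have $\Var_\sigma\cR=0$, and Proposition \ref{pro:E}(a) gives
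\[
\Var_\sigma E_M^+=\sum_{M'\subsetneq M,\ s_{M'}=\sigma}(-1)^{\dim M'}\kappa^+(M,M')E^+_{M'}\qquad(s_M<\sigma).
\]

Let $k=\codim L$, and choose $\mathbf s$ with $N(L,\mathbf s)\neq0$ by Lemma \ref{lem:flags}. Apply $\Var_{s_1},\dots,\Var_{s_{k-1}}$, in this order, to the principal branch. Then take the singular part at $s_k=s_L$, using Proposition \ref{pro:E}(b). Each of these $k$ steps increases the codimension of the subspaces involved. So codimension exactly $k$ is reached only along flags of type $\mathbf s$, where $\kappa=r$ at every step. The singular part is therefore
\[
C\sum_{\codim L'=k}N(L',\mathbf s)Z_{L'}+\big(\text{a linear combination of $Z_{L'}$ with }\codim L'>k\big),
\]
with a constant $C\neq0$. After grouping by $W$-orbits, the coefficient of $Z_L$ is $C|W\cdot L|N(L,\mathbf s)\neq0$, by \eqref{eq:NW}. Hence $A_L\neq0$ for one of the branches in the linear combination. All paths used cross $(-\infty,0]$ only once, which gives the statement on $z$.
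\end{proof}

\begin{cor}\label{cor:log}
The resolvent lifts meromorphically to a cover of $\C\setminus\{0\}$ with branch points of finite order if and only if there is no even integer $d$ with $\max(\delta,1)\leq d\leq n-1$. In this case the branch points have order two. The condition holds for all $\X$ of rank at most two.
\end{cor}
\begin{proof}
By Proposition \ref{pro:residual}(a), the condition says that no $Z_L$ with $L\neq V$ contains a logarithm. If it fails, Theorem \ref{thm:main}(c) and Lemma \ref{lem:independent} show that the coefficient of the logarithm in \eqref{eq:main} is nonzero for some branch and some $f$ and $y$.
\end{proof}

\section{The residue operators}

\subsection{Residue operators and eigenspace representations}
By \eqref{eq:main}, as $s\to s_0\in\cS\setminus\{0\}$ in $\C^+$, every branch has an expansion
\[
\widetilde\cR(s)=\frac{(\Res^0f)(y)}{s-s_0}+\frac{(\Res^1f)(y)}{(s-s_0)^{1/2}}+O\big(|\log(s-s_0)|\big).
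\]
We call $\Res^0$ and $\Res^1$ the \emph{residue operators} of the branch at $s_0$. We say that $z_0=-i\sqrt{s_0}$ is a \emph{resonance} if one of them is nonzero for some branch. For $d=0,1$ let
\[
\Lambda_d=\{c_L;\ L\text{ residual},\ \dim L=d,\ o(c_L)=d-n\},
\]
and let $\Lambda_d^+$ be the set of dominant elements of $\Lambda_d$. The condition $o(c_L)=d-n$ means $j_L=0$, and it is automatic for $d=0$. Both sets can be read off from \eqref{eq:mu} and \eqref{eq:L}.

\begin{thm}\label{thm:residues}
The resonances are exactly the points $-i|\nu|$ with $\nu\in\Lambda_0\cup\Lambda_1$. For each branch and $d=0,1$ there are constants $b_\nu$ such that the residue operator at $s_0$ is
\[
\Res^df=\sum_{\nu\in\Lambda_d^+,\ |\nu|^2=s_0}b_\nu\,f\times\varphi_\nu .
\]
The closure of its range is $\bigoplus_{b_\nu\neq0}\mathcal E_{(\nu)}(\X)$. Every $\nu\in\Lambda_0^+\cup\Lambda_1^+$ has $b_\nu\neq0$ on some branch.
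\end{thm}
\begin{proof}
We first check that $\nu\in\Lambda_1$ is the center of only one residual line. The order of $Q$ at $\nu$ is at least $-n$, so $P$ vanishes there to order at most one. Hence the stabilizer of $\nu$ in $W$ is trivial or generated by one reflection. If $L$ and $L'$ are residual lines with center $\nu$, then $w_{\Psi_L}w_{\Psi_{L'}}$ fixes $\nu$ and has determinant one. So it is the identity, and $L=L'$.

By \eqref{eq:ZL} and \eqref{eq:leading}, the formula for $\Res^d$ now holds with $b_\nu$ a nonzero multiple of a single $A_L$. The last assertion is thus Theorem \ref{thm:main}(c). Invariant polynomials separate the dominant points $\nu$. So, replacing $f$ by $Df$ for a suitable invariant differential operator $D$, we can isolate each term of the sum. This gives the range, by Section \ref{sub:reps}, and shows that $\Res^d\neq0$ as soon as some $b_\nu\neq0$.
\end{proof}

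\subsection{Existence of resonances}

\begin{thm}\label{thm:existence}
The Laplacian of $\X$ has resonances if and only if one of the following holds:
\begin{enumerate}
\item $\delta=0$;
\item $\delta=1$, and the simple factor of $\g$ without a compact Cartan subalgebra is $\mathfrak{sl}(3,\R)$ or $\mathfrak{so}(q,q)$ with $q\geq3$ odd.
\end{enumerate}
A nonzero operator $\Res^0$ occurs exactly in case {\rm(a)}. If $\delta\geq3$, every branch is bounded near every $s_0>0$.
\end{thm}
\begin{proof}
The least dimension of a residual subspace is $\delta$. This proves everything except the criterion for $\delta=1$. Residual subspaces of a product are products of residual subspaces, and orders add. So we must decide whether $\Lambda_1\neq\emptyset$ for $\g$ simple with $\delta=1$. By the classification \cite[Ch.~X]{He1}, $\g$ is $\mathfrak{sl}(3,\R)$ or $\mathfrak{so}(p,q)$ with $p\geq q$ both odd and $p\geq3$.

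For $\mathfrak{sl}(3,\R)$ take the line $\nu_\beta=\frac12$, with center $c=\beta/2$. For the roots $\gamma\neq\pm\beta$ we have $c_\gamma=\pm\frac14$. So $o(c)=-1$ and $c\in\Lambda_1$.

For $\mathfrak{so}(p,q)$ we have $n=q=2m+1$ and $\Phi=\{\pm e_i\pm e_j;\ i<j\}$. If $p=q$, the regular point $\rho=(2m,\dots,1,0)$ is the center of a residual line with frame $\{e_{2j-1}\pm e_{2j};\ 1\leq j\leq m\}$. The system $\Psi_{\{\rho\}}$ has $2m(m+1)$ odd and $2m^2$ even positive roots. So $o(\rho)=-2m=1-n$ and $\rho\in\Lambda_1$.

Let $p>q$. Orthogonal roots of $\Phi$ have equal or disjoint supports. Since $q$ is odd, every center $c$ is orthogonal to some $e_j$. As $e_j\in\Sigma_*$, we get $P(c)=0$. There is no frame with $n$ elements, so $Q$ has order at least $1-n$ at $c$. Hence $o(c)>1-n$ and $\Lambda_1=\emptyset$.
\end{proof}

\subsection{The principal branch}
Let $L$ be residual. Then $c_L$ is regular for $\Psi_L$, so it determines simple roots of $\Psi_L$. Since $\Psi_L$ is split, the Weyl group of each of its irreducible components contains $-1$. The possible types are therefore
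\[
C_k\ (k\geq1),\qquad D_{2m}\ (m\geq2),\ E_7,\ E_8,\ G_2,\qquad B_k\ (k\geq3),\ F_4,
\]
where $A_1=C_1$ and $B_2=C_2$.

\begin{thm}\label{thm:principal}
Let $L\neq V$ be residual. On the principal branch, $A_L\neq0$ if and only if each irreducible component of $\Psi_L$ either is of type $C_k$, or is of type $D_{2m}$, $E_7$, $E_8$ or $G_2$ and has only odd simple roots.
\end{thm}

The proof rests on a wall-crossing formula. Let $\Psi$ be a split graded root system which spans a Euclidean space $U$ of dimension $k$, and set
\[
\omega(x)=\prod_{\gamma>0\text{ even}}\inner x\gamma\prod_{\gamma>0\text{ odd}}\inner x\gamma^{-1}.
\]
By Lemma \ref{lem:graded}(a), $\omega$ is admissible and of degree $-k$. A linear subspace $M$ is residual if and only if $\Psi\cap M^\perp$ is split of rank $\codim M$. By Lemma \ref{lem:graded}(b), every residual hyperplane of such an $M$ has the form $M\cap\alpha^\perp$ with $\alpha\in\Psi\cap M$. So every regular $a\in U$ is a base point, and the $T_M^\pm$ depend only on its chamber.

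Define $\kappa(\omega;a)$ by requiring that the term of $\{0\}$ in formula \eqref{eq:Plemelj} for $T_U^+$ be $(-2\pi i)^k\kappa(\omega;a)$ times the Dirac measure. Put $\kappa(c\,\omega;a)=c\,\kappa(\omega;a)$ for $c\in\R$. This number is invariant under isometries. It is multiplicative for orthogonal sums of root systems, because the $T_M^\pm$ are then tensor products. For $k=1$ we have $\kappa(1/x;a)=-\operatorname{sign}a$.

\begin{lem}\label{lem:wall}
Let $a$ and $a'$ lie in adjacent chambers, with $\inner a\alpha<0<\inner{a'}\alpha$ for a root $\alpha$, and let $b$ be an interior point of their common face. For $x\in\alpha^\perp$ and $e=\alpha/|\alpha|$ set
\[
\omega'(x)=\lim_{t\to0}t\,\omega(x+te),\qquad\omega''(x)=\lim_{t\to\infty}t\,\omega(x+te).
\]
Then
\begin{equation}\label{eq:wall}
\kappa(\omega;a)-\kappa(\omega;a')=\kappa(\omega';b)+\kappa(\omega'';b),
\end{equation}
where the numbers on the right are defined in the same way on $\alpha^\perp$.
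\end{lem}
\begin{proof}
Let $\omega^\perp$ be the function attached to $\Psi\cap\alpha^\perp$. If the line $\R\alpha$ is residual, then $\omega/\omega^\perp=r/t$ on it, and $\omega''=r\omega^\perp$. Otherwise $\omega/\omega^\perp$ has degree less than $-1$, and $\omega''=0$.

We expand $T^+_{U,a}$ in two ways in the distributions $T_M^-$ of the base point $a'$, and compare the coefficients of $(-2\pi i)^k$ times the Dirac measure. By Lemma \ref{lem:cross}, $T^+_{U,a}-T^+_{U,a'}$ is $-2\pi i$ times the distribution $T^+_{\alpha^\perp,b}$ of the residue $\omega'$. So the coefficient is $\kappa(\omega;a')+\kappa(\omega';b)$.

Alternatively, apply \eqref{eq:Plemelj} with base point $a$, and then move each $a_M$ to $a'_M$. Only $M\cap\alpha^\perp$ with $\alpha\in M$ can be crossed. So a new term at $\{0\}$ arises only from $M=\R\alpha$, if this line is residual. In that case $\kappa(U,\R\alpha)=\kappa(\omega^\perp;b)$ by Proposition \ref{pro:Plemelj}, and \eqref{eq:cross} contributes the factor $2\pi i\,r$. So the coefficient is $\kappa(\omega;a)-\kappa(\omega'';b)$.
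\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:principal}]
By \eqref{eq:Aprincipal} and Proposition \ref{pro:Plemelj}, $A_L$ is a nonzero multiple of $\kappa(\omega;-c_L)$ for $\Psi=\Psi_L$. It suffices to find the chambers on which $\kappa(\omega;\cdot)\neq0$ for irreducible $\Psi$. We first make \eqref{eq:wall} explicit in two situations.

(i) \emph{Let $\alpha$ be even.} Then $\omega'=0$. The reflection in $\alpha$ preserves the grading and changes the sign of $\omega$. So \eqref{eq:wall} becomes
\[
2\kappa(\omega;a)=\kappa(\omega'';b).
\]
Suppose moreover that $\alpha$ is long, or that $\Psi=G_2$. (If there is one root length, all roots are long.) Then every root orthogonal to $\alpha$ is strongly orthogonal to it. If $\R\alpha$ were residual, $k-1$ strongly orthogonal odd roots in $\alpha^\perp$ would give an abelian subspace of $\mathfrak p'\subset\g_\Psi$ of dimension $k-1$ which commutes with the subalgebra $\mathfrak{su}(2)$ of $\alpha$. But $\g_\Psi$ is split of rank $k$, so the centralizer of such a subspace has semisimple part $0$ or $\mathfrak{sl}(2,\R)$. Hence $\omega''=0$, and $\kappa(\omega;\cdot)$ vanishes on every chamber with a face in $\alpha^\perp$.

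(ii) \emph{Let $\alpha$ be odd and long.} The roots $\gamma$ with $\inner\gamma{\alpha^\vee}=1$ form pairs $\{\gamma,\alpha-\gamma\}$ of opposite parities. Let $l$ be the number of pairs. Then
\[
\omega(x)=\pm\frac{\omega^\perp(x)}{\inner x\alpha}\prod_\gamma\frac{\inner x\gamma}{\inner x{\gamma-\alpha}},
\]
where $\gamma$ runs over the even members of the pairs. Hence $\omega'=\pm\omega^\perp/|\alpha|$ and $\omega''=(-1)^l\omega'$. Comparing degrees shows that $\Psi\cap\alpha^\perp$ is split of rank $k-1$. The jump \eqref{eq:wall} is $0$ if $l$ is odd and $2\kappa(\omega';b)$ if $l$ is even. The values of $l$ are
\[
\begin{array}{c|ccccccc}
\Psi&B_k&C_k&D_k&E_7&E_8&F_4&G_2\\ \hline
l&2k-3&k-1&2k-4&16&28&7&2
\end{array}
\]

\emph{Types $D_{2m}$, $E_7$, $E_8$, $G_2$.} By (i), $\kappa(\omega;\cdot)$ vanishes on the chambers with an even simple root. There is an odd long root $\alpha$; for $G_2$, note that four of the six positive roots are odd. The components of $\Psi\cap\alpha^\perp$ are split and simply laced, so $\kappa(\omega^\perp;\cdot)\not\equiv0$ by induction on the rank, starting from $A_1$. By (ii), $\kappa(\omega;\cdot)$ has a nonzero jump. It is thus nonzero on some chamber, which has only odd simple roots. Any two such chambers are related by an element of the Weyl group which preserves the grading, and hence $\omega$ up to sign. So $\kappa(\omega;\cdot)$ is nonzero on all of them.

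\emph{Types $B_k$, $k\geq3$, and $F_4$.} By (i) and (ii), there is no jump across the hyperplane of a long root. Each chamber has two long simple roots $\alpha_1,\alpha_2$ generating a system $A_2$. So $\kappa(\omega;\cdot)$ takes the same value on the six images of the chamber under the Weyl group of this $A_2$. One of $\alpha_1,\alpha_2,\alpha_1+\alpha_2$ is even, and its hyperplane contains a face of one of the six chambers. By (i), the value is $0$.

\emph{Type $C_k$.} Here $\g_\Psi=\mathfrak{sp}(k,\R)$. In suitable orthonormal coordinates, $\omega$ is a multiple of
\[
\omega_k=\prod_i\frac1{x_i}\prod_{i<j}\frac{x_i-x_j}{x_i+x_j}.
\]
We show by induction that $\kappa(\omega_k;a)$ is always an odd integer. This is clear for $k=0,1$. Suppose that the chamber of $a$ has an even simple root, say with hyperplane $x_1=x_2$. With $v=(x_1+x_2)/\sqrt2$ we find $\omega_k''=\pm2v^{-1}\omega_{k-2}(x_3,\dots,x_k)$. By (i), $\kappa(\omega_k;a)$ is, up to sign, a value of $\kappa(\omega_{k-2};\cdot)$. If all simple roots are odd, cross the face of the long simple root. The new chamber has an even simple root. By (ii), the jump is $0$ or $\pm2\kappa(\omega_{k-1};b)$, an even integer. This completes the induction.
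\end{proof}

\begin{cor}\label{cor:finite}
Let $\g$ be simple with $\delta=0$. The dominant $\nu$ which occur in the operators $\Res^0$ of the principal branch are the following:
\begin{enumerate}
\item none, if $\g=\mathfrak{sp}(n,\R)$ with $n\geq3$, or $\g=\mathfrak f_{4(4)}$;
\item all $\nu\in\Lambda_0^+$, if $\g=\mathfrak{so}(p,q)$ with $p-q$ odd;
\item in all other cases, exactly those for which $\mathcal E_{(\nu)}(\X)$ is finite dimensional.
\end{enumerate}
\end{cor}
\begin{proof}
We claim that $\Psi_{\{\nu\}}=\Phi^\vee$ for $\nu\in\Lambda_0$. This is clear on components of rank one. For another component, consider its complex Lie algebra, and the automorphism which fixes the Cartan subalgebra and multiplies each root vector $X_\gamma$ by $e^{\pi i\inner\nu\gamma}$. The elements $X_\gamma+X_{-\gamma}$, for the coroots $\gamma$ of a frame of $\nu$ in this component, span another Cartan subalgebra. The automorphism is $-1$ on it. Such an automorphism is an involution, so all $\inner\nu\gamma$ are integers, as claimed.

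In case (a), $\Phi^\vee$ is $B_n$ or $F_4$. In case (b) it is $C_n$. So both follow from Theorem \ref{thm:principal}. In case (c), the components of $\Phi^\vee$ are of type $A_1$, $D_{2m}$, $E_7$, $E_8$ or $G_2$. For these types, the grading with only odd simple roots is split, since it defines a quasi-split algebra and $-1$ is in the Weyl group. So a dominant $\nu$ occurs if and only if $P(\nu)\neq0$ and
\begin{equation}\label{eq:integral}
\nu_\beta\in\wrho_\beta+\Z
\end{equation}
for all simple roots $\beta$ of $\Phi$.

It is equivalent to require \eqref{eq:integral} for the simple roots of $\Sigma_*$. Indeed, if $\Phi\neq\Sigma_*$, the short simple roots of $\Sigma_*$ form a chain $\gamma_1,\dots,\gamma_m$, with $\gamma_1$ joined to a long simple root $\beta$, and $\wrho_{\gamma_j}\in\Z$. The simple roots of $\Phi^\vee$ are the coroots of the long simple roots and the $\beta^\vee+\gamma_1^\vee+\dots+\gamma_j^\vee$, $1\leq j\leq m$.

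Under this condition, $P(\nu)\neq0$ implies \eqref{eq:CH}, by the position of the zeros of the $P_\beta$. Conversely, \eqref{eq:CH} gives $\nu_\gamma\geq\rho_\gamma\geq\wrho_\gamma$ for all $\gamma\in\Sigma_*^+$, and hence $P(\nu)\neq0$.
\end{proof}

\begin{rem}
For $\SL(N,\R)/\SO(N)$, let $b$ be the length of the roots. Then
\[
\cS=\big\{b^2(a_1^2+\dots+a_k^2);\ 0\leq k\leq N/2,\ a_j\in\N+\tfrac12\big\}.
\]
The corresponding subspaces have dimension $N-1-k$, and $\Psi_L$ is a sum of $k$ systems $A_1$. So all those with $k\geq1$ contribute on the principal branch. For $N=3$ there are only residual lines, and $\Lambda_1^+=(\N+\frac12)\rho$. This gives the resonances and residue operators of the main theorem of \cite{HPP1}. For $N=4$, the first singularity, at $s_0=b^2/4$, has leading term $(s-s_0)\log(s-s_0)$. The resonances are the points $-ib\sqrt{a_1^2+a_2^2}$ with $a_1\neq a_2$ in $\N+\frac12$. For $N\geq5$ we have $\delta\geq2$, and there are none.
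\end{rem}

\begin{rem}
The two cases of rank two left open in \cite{HPP3} are as follows. For $\SO_0(p,2)$ with $p\geq3$ odd, the positive roots are $e_1$, $e_2$ and $e_1\pm e_2$, and
\[
\Lambda_0^+=\{(x_1,x_2);\ x_j\in\tfrac p2-1+\N,\ x_1>x_2\},\qquad\Lambda_1^+=\{(x,x);\ x\in\tfrac p2-1+\N\}.
\]
All these parameters occur on the principal branch. The representation is finite dimensional exactly when $x_1-x_2$ is odd.

For the split group $G_2$, with simple roots $\alpha_1,\alpha_2$, the set $\Lambda_1$ is empty. The set $\Lambda_0^+$ consists of the $\nu$ for which $\inner\nu{\alpha_1^\vee}$ and $\inner\nu{\alpha_2^\vee}$ are positive integers, not both even. If both are odd, the representation is finite dimensional and occurs on the principal branch. Otherwise it is infinite dimensional and occurs only on other branches.
\end{rem}

\begin{thebibliography}{HPP3}

\bibitem[BV]{BV} A. Boysal and M. Vergne, \emph{Paradan's wall crossing formula for partition functions and Khovanski--Pukhlikov differential operator}, Ann. Inst. Fourier \textbf{59} (2009), 1715--1752.

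\bibitem[GZ]{GZ} L. Guillop\'e and M. Zworski, \emph{Polynomial bounds on the number of resonances for some complete spaces of constant negative curvature near infinity}, Asymptotic Anal. \textbf{11} (1995), 1--22.

\bibitem[HO]{HO} G. J. Heckman and E. M. Opdam, \emph{Yang's system of particles and Hecke algebras}, Ann. of Math. \textbf{145} (1997), 139--173.

\bibitem[He1]{He1} S. Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.

\bibitem[He2]{He2} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem[Hi]{Hi} J. Hilgert, \emph{Quantum-classical correspondences for locally symmetric spaces}, arXiv:2303.00578.

\bibitem[HP]{HP} J. Hilgert and A. Pasquale, \emph{Resonances and residue operators for symmetric spaces of rank one}, J. Math. Pures Appl. \textbf{91} (2009), 495--507.

\bibitem[HPP1]{HPP1} J. Hilgert, A. Pasquale and T. Przebinda, \emph{Resonances for the Laplacian on Riemannian symmetric spaces: the case of $\SL(3,\R)/\SO(3)$}, Represent. Theory \textbf{21} (2017), 416--457; arXiv:1411.6527.

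\bibitem[HPP2]{HPP2} J. Hilgert, A. Pasquale and T. Przebinda, \emph{Resonances for the Laplacian on products of two rank one Riemannian symmetric spaces}, J. Funct. Anal. \textbf{272} (2017), 1477--1523.

\bibitem[HPP3]{HPP3} J. Hilgert, A. Pasquale and T. Przebinda, \emph{Resonances for the Laplacian: the cases $BC_2$ and $C_2$ (except $\SO_0(p,2)$ with $p>2$ odd)}, arXiv:1511.00488.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem[KW]{KW} A. W. Knapp and N. R. Wallach, \emph{Szeg\"o kernels associated with discrete series}, Invent. Math. \textbf{34} (1976), 163--200.

\bibitem[La]{La} R. P. Langlands, \emph{On the Functional Equations Satisfied by Eisenstein Series}, Lecture Notes in Math. 544, Springer, 1976.

\bibitem[MV]{MV} R. Mazzeo and A. Vasy, \emph{Analytic continuation of the resolvent of the Laplacian on symmetric spaces of noncompact type}, J. Funct. Anal. \textbf{228} (2005), 311--368.

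\bibitem[MW]{MW} R. J. Miatello and C. E. Will, \emph{The residues of the resolvent on Damek--Ricci spaces}, Proc. Amer. Math. Soc. \textbf{128} (2000), 1221--1229.

\bibitem[Pa]{Pa} P.-E. Paradan, \emph{The moment map and equivariant cohomology with generalized coefficients}, Topology \textbf{39} (2000), 401--444.

\bibitem[Ph]{Ph} F. Pham, \emph{Singularities of Integrals}, Universitext, Springer, 2011.

\bibitem[St]{St} A. Strohmaier, \emph{Analytic continuation of resolvent kernels on noncompact symmetric spaces}, Math. Z. \textbf{250} (2005), 411--425.

\bibitem[Su]{Su} M. Sugiura, \emph{Conjugate classes of Cartan subalgebras in real semisimple Lie algebras}, J. Math. Soc. Japan \textbf{11} (1959), 374--434.

\end{thebibliography}

\end{document}
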